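\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}

\title[Invariant norms over local function fields]{Invariant norms on depth zero and principal series representations over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

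\begin{document}
\begin{abstract}
Let $G$ be a split reductive group over a local field $F$ of characteristic $p$. We prove that a finite length representation of $G(F)$ over $\Qp$ of depth zero has an invariant norm if and only if it satisfies Emerton's condition. When $p$ is good for $G$, we prove the same for all irreducible subquotients of principal series, of any depth. Our norms are supremum norms of automorphic forms on the projective line. To find these forms, we compute the coinvariants of an arbitrary depth zero representation under certain lattices. This also shows that Aubert duals of depth zero discrete series occur in the discrete automorphic spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
A basic problem in the $p$-adic Langlands program is to decide which smooth representations have an \emph{invariant norm}. Let $k$ be a finite field of characteristic $p$ and cardinality $q$, let $F=k((t))$, and let $G$ be a split connected reductive group over $k$, with split maximal torus $T$ and root system $\Phi$. A smooth representation $\pi$ of $G(F)$ over $\Qp$ embeds in a unitary Banach representation precisely when it has a $G(F)$-invariant ultrametric norm.

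The Jacquet modules of $\pi$ provide an obstruction. For a cocharacter $\mu$ of $T$, write $t^\mu$ for $\mu(t)$, write $P_\mu=M_\mu U_\mu$ for the parabolic subgroup whose unipotent radical has the roots $\beta$ with $\langle\beta,\mu\rangle>0$, and set
\[
h(\mu)=\tfrac14\sum_{\beta\in\Phi}|\langle\beta,\mu\rangle|.
\]
If $\pi$ has finite length, we call the eigenvalues of $t^\mu$ on the normalized Jacquet module $r_{P_\mu}(\pi)$ the \emph{$\mu$-exponents} of $\pi$. Normalize the valuation of $\Qp$ by $\val(q)=1$. Emerton \cite[Lemma 4.4.2]{Eme06} observed that an invariant norm forces
\begin{equation}\label{eq:E}
\val(a)\geq-h(\mu)\quad\text{for every }\mu\text{ and every }\mu\text{-exponent }a\text{ of }\pi.\tag{E}
\end{equation}
The problem is whether \eqref{eq:E} is also sufficient.

Over $p$-adic fields and for generic representations of $\GL_n$, this is the smooth case of the Breuil--Schneider conjecture \cite{BS07,Hu09}. Sorensen \cite{Sor13} and Caraiani--Emerton--Gee--Geraghty--Pa\v sk\=unas--Shin \cite{CEG16} proved many cases of it using automorphic forms on definite unitary groups. There are also local methods. Vign\'eras \cite{Vig08} treated tamely ramified principal series of $\GL_2$, Kazhdan--de Shalit \cite{KdS12} gave another approach to these through Kirillov models, and Gro\ss e-Kl\"onne \cite{GK14} obtained results for unramified principal series in higher rank. Dat \cite{Dat09} compared \eqref{eq:E} with the intermediate notion of \emph{local integrality}, which only asks for Hecke-stable lattices in the invariants of compact open subgroups.

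We solve the problem for two classes of representations, for all split groups and with no genericity hypothesis.

\begin{thmA}
Let $\pi$ be a smooth representation of $G(F)$ over $\Qp$. Assume that one of the following holds:
\begin{enumerate}[(a)]
\item $\pi$ has finite length and depth zero,
\item $p$ is good for $G$, and $\pi$ is irreducible with cuspidal support $(M,\sigma_0\otimes\chi)$, where $\sigma_0$ has depth zero and $\chi$ is any smooth character of $M(F)$.
\end{enumerate}
Then $\pi$ has a $G(F)$-invariant norm if and only if it satisfies \eqref{eq:E}.
\end{thmA}

In particular, for these representations local integrality implies the existence of a norm. Taking $M=T$ in (b) gives every irreducible subquotient of every principal series, however wildly ramified. Every prime is good in type $A$, and every $p>5$ is good in all types. We do not settle the problem for the remaining representations of positive depth, nor for non-split groups. For split groups, Proposition \ref{ss:criterion} reduces the general case to the existence of linear forms invariant under a congruence subgroup.

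As in \cite{Sor13}, our norms are supremum norms of automorphic forms. However, a cocompact lattice only detects representations that are unitary over $\bC$, so we use non-uniform lattices instead. This raises two questions: whether $\pi$ occurs as a \emph{sub}representation of automorphic forms, and whether the resulting forms are $p$-adically bounded in the cusps.

We answer the first question as follows. For a point $y$ in the apartment of $T$, write $G_y^+$ for the pro-$p$ radical of its parahoric subgroup. In \ref{ss:lattices}, we define a congruence subgroup $\Gamma_y$ of $G(k[t^{\pm1}])$ that is opposite to $G_y^+$. When $y$ is the origin, these two groups are the kernels of $G(k[[t]])\to G(k)$ and $G(k[t^{-1}])\to G(k)$.

\begin{thmB}
Let $\pi$ be a smooth representation of $G(F)$ of depth zero over a field of characteristic different from $p$. Then the natural map $\pi^{G_y^+}\to\pi_{\Gamma_y}$ from invariants to coinvariants is an isomorphism.
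\end{thmB}

One can view Theorem B as an automorphic counterpart of the tame case of the Katz--Gabber extension theorem \cite{Kat86}. At Iwahori level, it amounts to the known description of automorphic forms on $\mathbb P^1$ with Iwahori level at two points, for which see A.~Prasad \cite{Pra02}. For supercuspidal $\pi$, invariant linear forms come from Poincar\'e series, as in work of Gan--Harris--Sawin \cite{GHS24}. Theorem B treats all depth zero representations at once, including the non-tempered Langlands quotients. This has the following consequence over $\bC$, which is predicted by Arthur's conjectures and extends the Iwahori-spherical case in \cite{Pra02}.

\begin{thmC}
Assume that $G$ is semisimple, and let $\pi$ be the Aubert dual of an irreducible square-integrable representation of $G(F)$ of depth zero. Then $\pi$ occurs in $L^2(\Gamma_y\backslash G(F))$ with multiplicity $\dim\pi^{G_y^+}$. In particular, $\pi$ is the component at $0$ of a discrete automorphic representation over $k(t)$ that is unramified outside $\{0,\infty\}$ and has depth zero at $\infty$.
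\end{thmC}

To prove Theorem B, we use the Schneider--Stuhler presentation \cite{SS97,MS10} to view $\Gamma_y$-invariant linear forms as sections of a sheaf on a fundamental domain in the building. This domain is star-shaped about $y$. A theorem of Howlett--Lehrer \cite{HL94} shows that sections extend uniquely along every ray from $y$. Transport along geodesics by means of this theorem also appears in Dat's work on second adjointness \cite{Dat09b}. We then reach the representations in Theorem A.(b) using Eisenstein series.

For the second question, we show that our automorphic forms satisfy linear recurrences in the cusps. These recurrences have integral coefficients when $\val(a)\leq h(\mu)$ for all exponents $a$, which is the inequality \emph{opposite} to \eqref{eq:E}. We deduce it from \eqref{eq:E} by a convexity argument, in the spirit of \cite{Dat09}. The arithmetic input is the rationality of rank one reducibility points, which follows from \cite{GL17,GHS24}.

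\subsection*{Outline}
In \S\ref{s:coinv}, we prove Theorem B. In \S\ref{s:global}, we embed the representations of Theorem A in spaces of automorphic forms. In \S\ref{s:growth}, we estimate these forms in the cusps and prove Theorem C. In \S\ref{s:emerton}, we study condition \eqref{eq:E} and prove Theorem A.

\subsection*{Notation}
Write $\cO$ for $k[[t]]$ and $\bF$ for $k(t)$, so that $F$ is the completion of $\bF$ at $0$. Write $\bA$ for the adeles of $\bF$ and $\bA^0$ for the adeles away from $0$. A \emph{congruence subgroup} is a group $G(\bF)\cap K$, where $K$ is a compact open subgroup of $G(\bA^0)$. We view it as a discrete subgroup of $G(F)$.

Write $X^*$ and $X_*$ for the character and cocharacter groups of $T$, and write $W$ for the Weyl group. Fix a system of positive roots. All parabolic and Levi subgroups contain $T$, and $A_M$ denotes the maximal central torus of $M$. All representations are smooth, and $\Ind$ denotes normalized parabolic induction. We fix an isomorphism of fields $\Qp\cong\bC$, and hence a square root of $q$ in $\Qp$. The modulus character of $P_\mu$ takes the value $q^{-2h(\mu)}$ on $t^\mu$.

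\section{Coinvariants in depth zero}\label{s:coinv}
In this section, we prove Theorem B. We first construct the lattices $\Gamma_y$ and fundamental domains for them. Next, we describe invariant linear forms as sections of a sheaf. Finally, we compute these sections one ray at a time. The coefficient field is any field of characteristic different from $p$.

\subsection{}\label{ss:parahoric}
Write $\cB$ for the reduced building of $G(F)$, and write $\cA$ for the apartment of $T$. Fix root homomorphisms $x_\alpha$ over $k$. For an affine root $\psi=\alpha+n$, write $U_\psi$ for the finite group $x_\alpha(kt^n)$.

For $x$ in $\cB$, write $G_x$ for its parahoric subgroup and $G_x^+$ for the pro-$p$ radical of $G_x$. When $x$ lies in $\cA$, the group $G_x^+$ is topologically generated by $T(1+t\cO)$ and the $U_\psi$ with $\psi(x)>0$. The quotient $G_x/G_x^+$ is then a finite reductive group whose root subgroups are the images of the $U_\psi$ with $\psi(x)=0$. For $x'$ sufficiently close to $x$, we have $G_x^+\subseteq G_{x'}^+\subseteq G_{x'}\subseteq G_x$.

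We say that $\pi$ has \emph{depth zero} if it is spanned by the subspaces $\pi^{G_x^+}$ for $x$ in $\cB$.

\subsection{}\label{ss:lattices}
For $y$ in $\cA$, let $K_y$ be the closed subgroup of $G(k((t^{-1})))$ generated by $T(1+t^{-1}k[[t^{-1}]])$ and the $U_\psi$ with $\psi(y)<0$. It is the pro-$p$ radical of a parahoric subgroup at $\infty$. Form the congruence subgroup
\[
\Gamma_y=G(k[t^{\pm1}])\cap K_y,
\]
and write $\Gamma_{y,x}$ for the stabilizer in $\Gamma_y$ of a point $x$ of $\cB$.

Suppose that $c$ lies in the interior of an alcove of $\cA$. The \emph{Birkhoff decomposition} (see \cite[Chapters 6 and 8]{AB08} or \cite[Proposition 1.1]{HNY13}) says that
\begin{itemize}
\item every $\Gamma_c$-orbit in $\cB$ meets $\cA$ in exactly one point,
\item for $x$ in $\cA$, the group $\Gamma_{c,x}$ is generated by the $U_\psi$ with $\psi(c)<0\leq\psi(x)$.
\end{itemize}

\subsection{}\label{ss:domain}
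Now fix any $y$ in $\cA$, and choose $c$ in an alcove whose closure contains $y$. Write $R$ for the group generated by the $U_\psi$ with $\psi(y)=0$ and $\psi(c)<0$. This finite group fixes $y$, and it maps isomorphically onto $K_c/K_y$. Hence $\Gamma_c=\Gamma_y\rtimes R$. Set $\cZ=R\cdot\cA$, which is a finite union of apartments containing $y$.

\begin{lem*}\hfill
\begin{enumerate}[(i)]
\item For $x$ in $\cA$, the group $\Gamma_{y,x}$ is generated by the $U_\psi$ with $\psi(y)<0\leq\psi(x)$.
\item Every $\Gamma_y$-orbit in $\cB$ meets $\cZ$ in exactly one point.
\end{enumerate}
\end{lem*}
\begin{proof}
The affine roots with $\psi(c)<0\leq\psi(x)$ satisfy $\psi(y)\leq0$, and no two of them have opposite gradients. By the commutator relations, those with $\psi(y)<0$ generate a normal subgroup of $\Gamma_{c,x}$. This subgroup lies in $\Gamma_y$, while the remaining $U_\psi$ lie in $R$. This proves (i). It also shows that the projection $\Gamma_c\to R$ sends $\Gamma_{c,x}$ into itself.

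For (ii), we have $\cB=\Gamma_c\cA=\Gamma_y\cZ$. Suppose that $\gamma ux=u'x'$, with $\gamma$ in $\Gamma_y$, with $u$ and $u'$ in $R$, and with $x$ and $x'$ in $\cA$. Then $x=x'$, so $u'^{-1}\gamma u$ fixes $x$. Therefore its projection $u'^{-1}u$ fixes $x$ too, and $ux=u'x'$.
\end{proof}

\subsection{}\label{ss:sheaf}
Let $\pi$ have depth zero, and write $V_x$ for $\pi^{G_x^+}$. This space only depends on the facet of $x$, and $V_{x'}\subseteq V_x$ for $x'$ near $x$. The cellular chain complex of $\cB$ with coefficients in the $V_x$ is a resolution of $\pi$ \cite[Theorem 2.4]{MS10}. Consequently, a linear form $\ell$ on $\pi$ is the same as a family of linear forms $\ell_x$ on the $V_x$ that is \emph{compatible}, meaning that $\ell_{x'}=\ell_x|_{V_{x'}}$ for all $x'$ near $x$.

For $x'$ near $x$, Lemma \ref{ss:domain} gives $\Gamma_{y,x'}=\Gamma_y\cap G_{x'}\subseteq\Gamma_{y,x}$. Hence restriction of linear forms makes the spaces
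\[
\cF_x=(V_x^*)^{\Gamma_{y,x}}
\]
into the stalks of a sheaf $\cF$ on $\cZ$ that is constant on facets.

\begin{lem*}
Restriction identifies $(\pi^*)^{\Gamma_y}$ with the space of global sections of $\cF$.
\end{lem*}
\begin{proof}
By Lemma \ref{ss:domain}.(ii), a section of $\cF$ extends uniquely to a $\Gamma_y$-invariant family on $\cB$. Every facet has a $\Gamma_y$-translate whose closure lies in $\cZ$, so this family is compatible.
\end{proof}

\subsection{}\label{ss:radial}
We use the following theorem of Howlett--Lehrer \cite[Theorem 2.4]{HL94}. Let $\mathsf U$ and $\overline{\mathsf U}$ be the unipotent radicals of opposite parabolic subgroups of a finite reductive group in characteristic $p$. Then, for any representation $V$ of this group on which $p$ is invertible, the natural map $V^{\overline{\mathsf U}}\to V_{\mathsf U}$ is bijective.

\begin{lem*}
Let $x\neq y$ be a point of $\cZ$, and let $x'\neq x$ be a point of the segment $[y,x]$ sufficiently close to $x$. Then $\cF_x\to\cF_{x'}$ is an isomorphism.
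\end{lem*}
\begin{proof}
As $R$ fixes $y$ and normalizes $\Gamma_y$, we may assume that $x$ lies in $\cA$. Among the affine roots vanishing at $x$, those with $\psi(y)<0$ and those with $\psi(y)>0$ define opposite unipotent radicals $\mathsf U$ and $\overline{\mathsf U}$ in $G_x/G_x^+$. By Lemma \ref{ss:domain}.(i), the image of $\Gamma_{y,x}$ is $\mathsf U$. Thus $\cF_x$ is the dual of $(V_x)_{\mathsf U}$.

An affine root vanishing at $x$ has the same sign at $x'$ as at $y$, so $V_{x'}=V_x^{\overline{\mathsf U}}$. Moreover, an affine root vanishing at $x'$ vanishes at $x$, and hence at $y$. Lemma \ref{ss:domain}.(i) therefore shows that $\Gamma_{y,x'}$ lies in $G_{x'}^+$, so $\cF_{x'}=V_{x'}^*$. Our map is thus the dual of $V_x^{\overline{\mathsf U}}\to(V_x)_{\mathsf U}$.
\end{proof}

\subsection{}
We can now compute the global sections of $\cF$.
\begin{proof}[Proof of Theorem B]
The group $\Gamma_{y,y}$ is trivial, so $\cF_y=V_y^*$. By Lemma \ref{ss:sheaf} and duality, it suffices to show that every $\ell_y$ in $\cF_y$ extends to a unique global section of $\cF$.

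Let $x$ be in $\cZ$, and note that $[y,x]$ lies in $\cZ$. Subdivide this segment at points $y=x_0,\dotsc,x_m=x$ so that each open interval $(x_{i-1},x_i)$ lies in a single facet. A section over $[y,x]$ is a tuple of elements of the $\cF_{x_i}$ such that consecutive entries have the same image over the interval between them. By Lemma \ref{ss:radial}, each entry has exactly one possible successor. Hence $\ell_y$ extends uniquely to $[y,x]$. Write $\ell_x$ for the value of this extension at $x$.

Any global extension of $\ell_y$ must equal $x\mapsto\ell_x$, so it remains to show that this family is a section. The section over the compact set $[y,x]$ extends to a section $s$ over an open neighborhood of $[y,x]$ in $\cZ$. For $x'$ near $x$, this neighborhood contains $[y,x']$, so uniqueness gives $\ell_{x'}=s_{x'}$. Thus our family agrees with a section near every point.
\end{proof}

\section{Invariant linear forms in positive depth}\label{s:global}
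In this section, we embed the representations of Theorem A in spaces of automorphic forms. We show that the existence of such an embedding is preserved by irreducible parabolic induction. We then show that the representations in Theorem A.(b) are irreducibly induced from twists of depth zero representations, after enlarging the center. We work over $\bC$.

\subsection{}\label{ss:global}
The following terminology will be convenient.
\begin{defn*}
A representation $\pi$ of $G(F)$ is \emph{global} if there exist a congruence subgroup $\Gamma$ and $\Gamma$-invariant linear forms $\ell_1,\dotsc,\ell_m$ on $\pi$ such that the map $v\mapsto(g\mapsto\ell_i(gv))_i$ from $\pi$ to $C^\infty(\Gamma\backslash G(F))^m$ is injective.
\end{defn*}
When $\pi$ is irreducible, one nonzero invariant linear form suffices.

\begin{lem*}
Let $\pi$ have finite length and depth zero, and let $\eta$ be a character of $(G/G_\der)(F)$. Then $\pi\otimes\eta$ is global.
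\end{lem*}
\begin{proof}
Choose one point $y$ in each facet of a closed alcove, and take a basis of $(\pi^*)^{\Gamma_y}$ for each such $y$. These bases are finite by Theorem B and admissibility. Theorem B also shows that the kernel of the resulting map has no nonzero $G_y^+$-invariants for any $y$. This kernel has depth zero, so it vanishes.

A unit of $k[t^{\pm1}]$ that is congruent to $1$ at $\infty$ equals $1$. Hence $\Gamma_y$ has trivial image in the split torus $G/G_\der$, and the same linear forms work for $\pi\otimes\eta$.
\end{proof}

\subsection{}\label{ss:eisenstein}
Next, we take leading terms of Eisenstein series.
\begin{lem*}
Let $Q=LU$ be a parabolic subgroup, and let $\tau$ be an irreducible global representation of $L(F)$. If $\pi=\Ind_Q^G\tau$ is irreducible, then it is global.
\end{lem*}
\begin{proof}
We may assume that $Q$ is proper. Extension by zero embeds $\tau$ in the space of functions on $L(\bF)\backslash L(\bA)$ that are invariant under some compact open subgroup of $L(\bA^0)$. These functions are automorphic forms, because over a function field admissibility can be checked at one place \cite[5.7, 5.8]{BJ79}. By inducing, we obtain a $G(F)$-equivariant embedding $f\mapsto\varphi_f$ of $\pi$ in the automorphic forms on $U(\bA)L(\bF)\backslash G(\bA)/K$. Here $K$ is a sufficiently small open subgroup of the standard maximal compact subgroup of $G(\bA^0)$.

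Extend the modulus character of $Q(\bA)$ to a function $H$ on $G(\bA)$ using the Iwasawa decomposition. The Eisenstein series
\[
E(f,s)(g)=\sum_{\gamma\in Q(\bF)\backslash G(\bF)}\varphi_f(\gamma g)H(\gamma g)^s
\]
converges for large $\operatorname{Re}s$, and it extends to a meromorphic function of $s$ valued in automorphic forms \cite[Theorem 2.3]{BL24}. The map $f\mapsto E(f,s)$ is equivariant for $\pi_s=\Ind_Q^G(\tau\otimes H^s)$, which we realize on the space of $\pi$.

Fix $f_0\neq0$, and choose $g$ with $\varphi_{f_0}(g)\neq0$. Multiplying $g$ on the left by an element of $A_L(F)$ preserves this condition. After moving $g$ far into the cusp of $Q$ in this way, the trivial coset is the only one on which $H(\gamma g)$ is maximal. Letting $s\to+\infty$ then shows that $E(f_0,s)$ is not identically zero. Write $m$ for its order at $s=0$.

Any $f$ in $\pi$ is fixed by a compact open subgroup $J$. As $\pi$ is irreducible, there exist left $J$-invariant functions $\phi_i$ in $C_c^\infty(G(F))$ such that the $\pi(\phi_i)f_0$ form a basis of $\pi^J$. Hence $f=\sum_ic_i(s)\pi_s(\phi_i)f_0$, where the $c_i$ are holomorphic near $0$. It follows that $E(f,s)$ has order at least $m$ at $s=0$. Therefore
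\[
f\longmapsto\lim_{s\to0}s^{-m}E(f,s)
\]
is a nonzero $G(F)$-equivariant map from $\pi$ to functions on $G(\bF)\backslash G(\bA)/K$. Evaluating at a suitable $g^0$ in $G(\bA^0)$ gives a nonzero linear form invariant under $G(\bF)\cap g^0K(g^0)^{-1}$.
\end{proof}

\subsection{}\label{ss:levi}
We now separate the wild part of the cuspidal support from its depth zero part. We use the following theorem of Roche \cite{Roc02}. Let $\sigma$ be an irreducible supercuspidal representation of $M(F)$, and let $Q=LU$ be a parabolic subgroup with $L\supseteq M$. Suppose that every element of $N_G(M)(F)$ preserving $\sigma$ up to unramified twist lies in $L(F)$. Then $\Ind_Q^G$ is an equivalence between the Bernstein blocks of $L(F)$ and $G(F)$ attached to $(M,\sigma)$.

\begin{lem*}
Assume that $X^*/\bZ\Phi$ and $X_*/\bZ\Phi^\vee$ are torsion-free, and let $\pi$ be as in Theorem A.(b). Then $\pi\cong\Ind_Q^G(\tau_0\otimes\eta)$ for some parabolic subgroup $Q=LU$, irreducible representation $\tau_0$ of $L(F)$ of depth zero, and character $\eta$ of $(L/L_\der)(F)$.
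\end{lem*}
\begin{proof}
Write $\chi_+$ for the restriction of $\chi$ to $T(1+t\cO)=X_*\otimes(1+t\cO)$. It corresponds to a homomorphism from $1+t\cO$ to the dual torus $\widehat T$, whose image $S$ is a finite $p$-group.

The dual group $\widehat G$ has simply connected derived subgroup, and $p$ is good. Hence the centralizer in $\widehat G$ of an element of $p$-power order is connected and is a Levi subgroup \cite{Ste75}. Levi subgroups inherit both hypotheses, so by induction the centralizer of $S$ is a Levi subgroup $\widehat L$. Write $L$ for the corresponding Levi subgroup of $G$. Its roots are the $\alpha$ for which $\chi\circ\alpha^\vee$ is trivial on $1+t\cO$, and its Weyl group is the stabilizer of $\chi_+$ in $W$. Because $\SL_2(F)$ is perfect, $\chi$ is trivial on the coroots and root subgroups of $M$. In particular, $L$ contains $M$.

The group $X_*/\bZ\Phi_L^\vee$ is torsion-free, so it is the cocharacter group of $L/L_\der$. Thus $\chi_+$ factors through $(L/L_\der)(1+t\cO)$, and we extend it to a character $\eta$ of $(L/L_\der)(F)$. Then $\chi\eta^{-1}$ is trivial on every $M_x^+$. Hence $\sigma_0\otimes\chi=\sigma_1\otimes\eta$, where $\sigma_1$ has depth zero.

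Let $n$ in $N_G(M)(F)$ preserve $\sigma_1\otimes\eta$ up to unramified twist. We claim that $n$ lies in $L(F)$. After multiplying by an element of $M(F)$, we may assume that $n$ normalizes $T$. Set $\theta={}^n\eta\cdot\eta^{-1}$. Both ${}^n\sigma_1$ and ${}^n\sigma_1\otimes\theta$ have depth zero. Therefore ${}^n\sigma_1$ has a nonzero vector $v$ fixed by some $M_x^+$, as well as a nonzero $\theta^{-1}$-eigenspace for some $M_{x'}^+$. By irreducibility, some translate $mv$ has nonzero projection to this eigenspace, so $\theta$ is trivial on $M_{mx}^+\cap M_{x'}^+$. As $mx$ and $x'$ lie in a common apartment, this intersection contains an $M(F)$-conjugate of $T(1+t\cO)$. Hence $n$ fixes $\chi_+$, which proves the claim.

Roche's theorem now gives $\pi\cong\Ind_Q^G\tau$ for an irreducible $\tau$ in the block of $(M,\sigma_1\otimes\eta)$. Parabolic induction preserves depth \cite{MP96}, so $\tau_0=\tau\otimes\eta^{-1}$ has depth zero.
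\end{proof}

\subsection{}\label{ss:positivedepth}
Finally, we remove the hypothesis on the center.
\begin{prop*}
Assume that $G_\der$ is simply connected. Then every $\pi$ as in Theorem A.(b) is global.
\end{prop*}
\begin{proof}
Embed $G$ in a split reductive group $\widetilde G$ with the same derived subgroup whose center is a torus. Then $\widetilde G$ satisfies the hypotheses of Lemma \ref{ss:levi}. There exists an irreducible representation $\widetilde\pi$ of $\widetilde G(F)$ whose restriction to $G(F)$ is a finite direct sum of conjugates of $\pi$ \cite{Hen01}. We may choose its cuspidal support $(\widetilde M,\widetilde\sigma)$ so that $\widetilde\sigma|_{M(F)}$ contains $\sigma_0\otimes\chi$.

Since $M_\der$ is split and simply connected, $\chi$ factors through $(M/M_\der)(F)$. Thus it extends to a character $\widetilde\chi$ of $\widetilde M(F)$. For some $x$, the $M_x^+$-invariants of $\widetilde\sigma\otimes\widetilde\chi^{-1}$ are nonzero. They contain an eigenvector for the abelian group $\widetilde M_x^+/M_x^+\subseteq(\widetilde G/G)(F)$. Extending its eigencharacter to $(\widetilde G/G)(F)$ shows that $\widetilde\sigma$ is a twist of a depth zero representation.

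Lemma \ref{ss:levi}, Lemma \ref{ss:global}, and Lemma \ref{ss:eisenstein} now provide a nonzero linear form $\ell$ on $\widetilde\pi$ that is invariant under a congruence subgroup. Take $v\neq0$ in $\pi$. The function $g\mapsto\ell(gv)$ on $\widetilde G(F)$ is locally constant and nonzero, so by weak approximation it is nonzero at some $g$ in $\widetilde G(\bF)$. Then $\ell\circ g$ restricts to a nonzero linear form on $\pi$ that is invariant under a congruence subgroup of $G(\bF)$.
\end{proof}

\section{Growth in the cusps}\label{s:growth}
In this section, we estimate the functions $g\mapsto\ell(gv)$. Reduction theory turns them into finitely many sequences indexed by dominant cocharacters, and Jacquet modules give linear recurrences for these sequences. We read off both a $p$-adic and an archimedean bound. Throughout, $\pi$ has finite length and arbitrary depth, $v$ is a vector in $\pi$, and $\ell$ is a linear form invariant under a congruence subgroup.

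\subsection{}\label{ss:reduction}
After shrinking our congruence subgroup, we may assume that it is the kernel $\Gamma$ of $G(k[t^{-1}])\to G(k[t^{-1}]/N)$ for some nonzero ideal $N$. The Birkhoff decomposition gives
\[
G(F)=\bigcup_\lambda G(k[t^{-1}])\,t^{-\lambda}\,G(\cO),
\]
where $\lambda$ runs over dominant cocharacters. The $G(k[t^{-1}])$-translates of $\ell$ form a finite set of $\Gamma$-invariant linear forms, and the $G(\cO)$-translates of $v$ form a finite set. Therefore it suffices to estimate sequences of the form
\[
f(\lambda)=\ell(t^{-\lambda}v).
\]

\subsection{}\label{ss:recurrence}
Let $\mu$ be dominant. The element $t^{-\mu}$ is central in $M_\mu(F)$, and the unnormalized Jacquet module $\pi_{U_\mu}$ has finite length. Hence $t^{-\mu}$ has a monic minimal polynomial $Q_\mu(X)=\sum_ib_iX^i$ on $\pi_{U_\mu}$. Its roots are the numbers $q^{h(\mu)}a^{-1}$, where $a$ runs over the $\mu$-exponents of $\pi$.

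\begin{lem*}
There exists a positive integer $c$ with the following property. If $\langle\beta,\lambda\rangle\geq c$ for all roots $\beta$ of $U_\mu$, then $\sum_ib_if(\lambda+i\mu)=0$.
\end{lem*}
\begin{proof}
Write $U$ for $U_\mu(F)$. Choose $n\geq1$ such that $v$ is fixed by the subgroup $U_n$ of $U$ generated by the $x_\beta(t^n\cO)$. Choose $c$ such that $F=N+t^{n-c}\cO$. For $\lambda$ as in the statement, induction along a central series of $U$ gives
\[
U=(\Gamma\cap U)\cdot t^{-\lambda}U_nt^\lambda.
\]
The vector $w=Q_\mu(t^{-\mu})v$ is fixed by $U_n$, because $t^{-i\mu}U_nt^{i\mu}$ contains $U_n$ for all $i\geq0$. Hence the function $u\mapsto\ell(ut^{-\lambda}w)$ on $U$ is constant. On the other hand, $w$ has zero image in $\pi_{U_\mu}$, and therefore so does $t^{-\lambda}w$. Thus the average of $t^{-\lambda}w$ over a sufficiently large compact open subgroup of $U$ vanishes. Our constant $\ell(t^{-\lambda}w)$ is therefore zero, which is the desired identity.
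\end{proof}

\subsection{}\label{ss:bounds}
Choose nonzero generators $\mu_1,\dotsc,\mu_r$ of the monoid of dominant cocharacters.
\begin{prop*}\hfill
\begin{enumerate}[(i)]
\item Suppose that $\val(a)\leq h(\mu)$ for every dominant $\mu$ and every $\mu$-exponent $a$. Then $g\mapsto\ell(gv)$ is $p$-adically bounded.
\item Suppose that $G$ is semisimple, and that $|a|>1$ in $\bC$ for every dominant $\mu\neq0$ and every $\mu$-exponent $a$. Then $g\mapsto\ell(gv)$ lies in $L^2(\Gamma\backslash G(F))$.
\end{enumerate}
\end{prop*}
\begin{proof}
Take one $c$ that works in Lemma \ref{ss:recurrence} for all the $\mu_j$, and write $d_j$ for the degree of $Q_{\mu_j}$. View $f(n_1\mu_1+\dotsb+n_r\mu_r)$ as a function of the non-negative integers $n_j$. The lemma applies to $\mu_j$ whenever $n_j\geq c$. Thus, with the other variables fixed, the value at $n_j=n\geq c$ is a linear combination of the values at $c\leq n_j<c+d_j$. The coefficients are those of the remainder of $X^{n-c}$ modulo $Q_{\mu_j}$. Doing this for each $j$ in turn expresses $f$ in terms of finitely many of its values.

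In case (i), the roots of the $Q_{\mu_j}$ are $p$-adically integral. Hence so are the coefficients of all these remainders, and $f$ is bounded.

In case (ii), choose $R_j<q^{h(\mu_j)}$ strictly larger than the absolute values of the roots of $Q_{\mu_j}$. The coefficients of the remainders are then $O(R_j^n)$, so $f$ is $O(\prod_jR_j^{n_j})$. For each positive root $\beta$, the group $\Gamma\cap t^{-\lambda}G(\cO)t^\lambda$ contains $x_\beta(N\cap t^{-\langle\beta,\lambda\rangle}\cO)$. Therefore the image of $G(k[t^{-1}])t^{-\lambda}G(\cO)$ in $\Gamma\backslash G(F)$ has volume $O(q^{-2h(\lambda)})$. As $h$ is additive on dominant cocharacters, the sum $\sum_\lambda|f(\lambda)|^2q^{-2h(\lambda)}$ is dominated by a product of convergent geometric series.
\end{proof}

\subsection{}
The archimedean bound yields our result on the discrete spectrum.
\begin{proof}[Proof of Theorem C]
Write $\pi'$ for the square-integrable representation whose Aubert dual is $\pi$. They have the same cuspidal support, so $\pi$ has depth zero. The central exponents of $\pi$ along a parabolic subgroup are those of $\pi'$ along the opposite parabolic subgroup \cite[Th\'eor\`eme 1.7]{Aub95}. Thus, if $a$ is a $\mu$-exponent of $\pi$, then $a^{-1}$ is a $(-\mu)$-exponent of $\pi'$. For $\mu\neq0$, Casselman's criterion \cite[Theorem 4.4.6]{Cas95} gives $|a^{-1}|<1$. By Proposition \ref{ss:bounds}.(ii), every $\Gamma_y$-invariant linear form maps $\pi$ into $L^2(\Gamma_y\backslash G(F))$. Theorem B now gives the multiplicity.

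For the last statement, choose $y$ with $\pi^{G_y^+}\neq0$. Let $K$ be the product of $K_y$ with the standard maximal compact subgroups outside $\{0,\infty\}$. Because $G$ is split and $k[t^{\pm1}]$ is a principal ideal domain, we have $G(\bA)=G(\bF)G(F)K$. Hence $\Gamma_y\backslash G(F)=G(\bF)\backslash G(\bA)/K$. The multiplicity space of $\pi$ is therefore a nonzero finite-dimensional unitary module for the Hecke algebra of $(G(\bA^0),K)$. Any simple submodule of it generates the required automorphic representation.
\end{proof}

\section{Emerton's condition}\label{s:emerton}
In this section, we prove Theorem A. The main step is to show that the lower bounds \eqref{eq:E} imply the upper bounds needed in Proposition \ref{ss:bounds}.(i). We first bound reducibility points in rank one, and we then pass to higher rank by convexity. These arguments apply in every depth.

\subsection{}\label{ss:necessary}
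We begin with Emerton's observation.
\begin{lem*}
If $\pi$ has finite length and has an invariant norm, then it satisfies \eqref{eq:E}.
\end{lem*}
\begin{proof}
Let $J$ be a principal congruence subgroup of $G(\cO)$. The projection $\pi^J\to(\pi_{U_\mu})^{J\cap M_\mu}$ is surjective, and it intertwines the Hecke operator $[Jt^\mu J]$ with $q^{2h(\mu)}t^\mu$ \cite[\S3.3, \S4.1]{Cas95}. Thus, for sufficiently small $J$ and every $\mu$-exponent $a$, the number $q^{h(\mu)}a$ is an eigenvalue of $[Jt^\mu J]$. This operator is a sum of translations, so it does not increase the norm. Hence its eigenvalues are integral.
\end{proof}

\subsection{}\label{ss:rankone}
Let $\sigma$ be an irreducible supercuspidal representation of $M(F)$, with central character $\omega_\sigma$. Define $\nu_\sigma$ in $\mathfrak a_M^*=\operatorname{Hom}(X_*(A_M),\mathbb R)$ by
\[
\langle\nu_\sigma,\mu\rangle=\val\omega_\sigma(t^\mu).
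\]
For a parabolic subgroup $P$, write $\rho_P$ for the half-sum of the roots of its unipotent radical.

\begin{lem*}
Let $H$ be a Levi subgroup of $G$, and let $P=MU$ be a maximal parabolic subgroup of $H$. If $\Ind_P^H\sigma$ is reducible, then $|\langle\nu_\sigma,\mu\rangle|\leq|\langle\rho_P,\mu\rangle|$ for every cocharacter $\mu$ of $A_M\cap H_\der$.
\end{lem*}
\begin{proof}
Work over $\bC$. Twisting by a positive character of $H(F)$ does not change $\omega_\sigma(t^\mu)$. We may therefore assume that $\sigma=\sigma_u\otimes\delta_P^{s/2}$, where $\sigma_u$ is unitary, $s$ is real, and $\delta_P$ is the modulus character.

We use the rank one theory of Harish-Chandra and Silberger \cite[\S5.4]{Sil79}, \cite{Sil80}. It says that reducibility forces $\sigma_u$ to be fixed by a nontrivial element $w$ of $N_H(M)/M$, and that $\pm s$ are the only real points of reducibility. If $s\neq0$, it also says that $\Ind_P^H\sigma$ has a square-integrable subquotient, and that it lies at the end of a complementary series, so that all its irreducible subquotients are unitarizable. As $w\mu=-\mu$, we obtain
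\[
\omega_\sigma(t^\mu)=\pm q^{-s\langle\rho_P,\mu\rangle}.
\]
Hence it suffices to show that $|s|\leq1$ and that $s$ is rational. We may assume that $s\neq0$.

Unitarizable representations have bounded matrix coefficients, so contracting central elements act on their unnormalized Jacquet modules with eigenvalues of absolute value at most $1$. The unnormalized Jacquet module of $\Ind_P^H\sigma$ has subquotients $\sigma_u\otimes\delta_P^{(1\pm s)/2}$. This gives $|s|\leq1$.

For rationality, we use the semisimple parameters of Genestier--Lafforgue \cite{GL17}, which are compatible with parabolic induction and central characters. The parameter of an irreducible tempered representation is the semisimplification of a tempered $L$-parameter \cite[Theorem 1.2]{GHS24}. Apply this to our square-integrable subquotient, whose parameter is that of $\sigma$. We see that, in every algebraic representation of $\widehat H$, the Frobenius eigenvalues of the parameter of $\sigma$ have absolute values in $q^{\bZ/2}$. Now $\mu$ is a character of $\widehat M$, and it occurs in such a representation. Therefore $|\omega_\sigma(t^\mu)|$ lies in $q^{\bZ/2}$, and taking $\mu\neq0$ shows that $s$ is rational.
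\end{proof}

\subsection{}\label{ss:polytope}
Fix a $W$-invariant inner product on $X^*\otimes\mathbb R$, and use it to view $\mathfrak a_M^*$ as a subspace. For a parabolic subgroup $P$ of $G$ with Levi factor $M$, write $\Delta_P\subset\mathfrak a_M^*$ for its set of simple relative roots. These are linearly independent, distinct ones have non-positive inner product, and $(\rho_P,\alpha)>0$ for all $\alpha$ in $\Delta_P$.

\begin{lem*}
Let $\nu$ be in $\mathfrak a_M^*$. Suppose that $\nu+\rho_P=\sum_{\alpha\in\Delta_P}c_\alpha\alpha$, and that $c_\alpha\geq0$ and $(\nu,\alpha)\leq(\rho_P,\alpha)$ for all $\alpha$ in $\Delta_P$. Then $|\langle\nu,\mu\rangle|\leq h(\mu)$ for all $\mu$ in $X_*(A_M)$.
\end{lem*}
\begin{proof}
Set $\xi=\nu+\rho_P$. Our inequalities give $(\xi,\xi)=\sum_\alpha c_\alpha(\xi,\alpha)\leq(2\rho_P,\xi)$. Thus they define a compact polytope in the span of $\Delta_P$, and it suffices to treat its vertices.

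If $c_\alpha=0$, then $(\xi,\alpha)\leq0<(2\rho_P,\alpha)$. Hence at most one of the two inequalities indexed by $\alpha$ is an equality, and at a vertex exactly one is. So, for a vertex $\xi$, there exists a subset $I$ of $\Delta_P$ such that $\xi$ lies in the span of $I$ and $2\rho_P-\xi$ is orthogonal to $I$.

Let $Q=LU$ be the parabolic subgroup containing $P$ that corresponds to $I$. The orthogonal decomposition $\rho_P=\rho_{P\cap L}+\rho_Q$ shows that $\xi=2\rho_{P\cap L}$. Therefore $\nu=\rho_{P\cap L}-\rho_Q=\rho_{P'}$, where $P'=(P\cap L)\overline U$. The unipotent radical of $P'$ contains at most one root from each pair $\pm\beta$, so $|\langle\rho_{P'},\mu\rangle|\leq h(\mu)$.
\end{proof}

\subsection{}\label{ss:symmetric}
We now show that Emerton's condition is symmetric.
\begin{prop*}
Let $\pi$ have finite length and satisfy \eqref{eq:E}. Then $|\val(a)|\leq h(\mu)$ for every $\mu$ and every $\mu$-exponent $a$ of $\pi$.
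\end{prop*}
\begin{proof}
Jacquet functors are exact, so we may assume that $\pi$ is irreducible. Write $(M,\sigma)$ for its cuspidal support, and set $\nu=\nu_\sigma$. Every $\mu$-exponent of $\pi$ equals $\omega_\sigma(t^{\mu'})$ for some $W$-conjugate $\mu'$ of $\mu$ lying in $X_*(A_M)$. As $h$ is $W$-invariant, it suffices to find a $P$ for which the hypotheses of Lemma \ref{ss:polytope} hold.

Consider the nonempty set of parabolic subgroups $P$ with Levi factor $M$ such that $\sigma$ is a subquotient of $r_P(\pi)$. Choose $P$ in this set with $(\nu,\rho_P)$ minimal. When $P_\mu=P$, the number $\omega_\sigma(t^\mu)$ is a $\mu$-exponent, and $h(\mu)=\langle\rho_P,\mu\rangle$. Thus \eqref{eq:E} says that $\nu+\rho_P$ is non-negative on the chamber of $P$. In other words, it is a non-negative combination of $\Delta_P$.

Now let $\alpha$ be in $\Delta_P$. We must show that $(\nu,\alpha)\leq(\rho_P,\alpha)$, so we may assume that $(\nu,\alpha)>0$. Write $P'$ for the parabolic subgroup adjacent to $P$ across the wall of $\alpha$. Write $Q$ for the parabolic subgroup generated by $P$ and $P'$, and write $H$ for its Levi factor. Then $\rho_{P'}=\rho_P-2\rho_{P\cap H}$, and $\rho_{P\cap H}$ is a positive multiple of $\alpha$. Hence $(\nu,\rho_{P'})<(\nu,\rho_P)$, so $\sigma$ does not occur in $r_{P'}(\pi)$.

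By transitivity of Jacquet functors, $\sigma$ occurs in $r_{P\cap H}(\tau)$ for some irreducible subquotient $\tau$ of $r_Q(\pi)$. This $\tau$ is a subquotient of $\Ind_{P'\cap H}^H\sigma$. If the latter were irreducible, then $\sigma$ would occur in $r_{P'\cap H}(\tau)$, and hence in $r_{P'}(\pi)$. So it is reducible, and Lemma \ref{ss:rankone} gives
\[
(\nu,\alpha)\leq(\rho_{P\cap H},\alpha)=(\rho_P,\alpha).\qedhere
\]
\end{proof}

\subsection{}\label{ss:criterion}
Combining this with \S\ref{s:growth} gives a criterion that is valid in every depth.
\begin{prop*}
A global representation of finite length has an invariant norm if and only if it satisfies \eqref{eq:E}.
\end{prop*}
\begin{proof}
Necessity is Lemma \ref{ss:necessary}. Conversely, assume \eqref{eq:E}, and let $\ell_1,\dotsc,\ell_m$ be as in Definition \ref{ss:global}. Proposition \ref{ss:symmetric} and Proposition \ref{ss:bounds}.(i) show that
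\[
\|v\|=\max_i\sup_{g\in G(F)}|\ell_i(gv)|_p
\]
is finite for every $v$. It is nonzero for $v\neq0$ by the choice of the $\ell_i$, so it is a $G(F)$-invariant norm.
\end{proof}

\begin{proof}[Proof of Theorem A]
In case (a), apply Lemma \ref{ss:global} and Proposition \ref{ss:criterion}.

In case (b), choose a central extension $G'\to G$ by a split torus such that $G'_\der$ is simply connected. This map is surjective on $F$-points and on cocharacters. Hence pulling $\pi$ back to $G'(F)$ affects neither condition \eqref{eq:E} nor the existence of an invariant norm, and it preserves hypothesis (b). Now apply Proposition \ref{ss:positivedepth} and Proposition \ref{ss:criterion} to $G'$.
\end{proof}

\end{document}
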